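\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=$(\arabic*)$}
\newcommand{\va}{\varepsilon}
\newcommand{\om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\f}{\frac}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\loc}{loc}
\numberwithin{equation}{section}
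\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Fine structure of Landau-de Gennes minimizers]{Fine structure of Landau-de Gennes minimizers with line defects in the vanishing elasticity limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study three-dimensional Landau-de Gennes minimizers in the logarithmic energy regime, where line defects and point defects coexist. We prove that the point defects of the limit do not accumulate at the lines. Outside a locally finite set, each line is a planar disclination of strength one half, and the minimizers keep this structure at all scales down to the core. We also expand the energy near the lines up to $o(1)$ and compute the exact limit of the bulk energy.
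\end{abstract}
\maketitle

\section{Introduction}

\subsection{Landau-de Gennes model}
In the Landau-de Gennes theory, a nematic liquid crystal in a bounded domain $\om\subset\R^3$ is described by a map $\Q$ into the space $\Ss_0$ of symmetric traceless $3\times3$ matrices. With one elastic constant, its energy is
\begin{equation}
E_\va(\Q,\om):=\int_\om e_\va(\Q)\ud x,\quad e_\va(\Q):=\f12|\na\Q|^2+\f1{\va^2}f(\Q),\tag{LdG}\label{LdG}
\end{equation}
where
$$
f(\Q)=k-\f a2\tr\Q^2-\f b3\tr\Q^3+\f c4(\tr\Q^2)^2,\quad a,b,c>0,
$$
and $k$ is chosen so that $\min f=0$. For some $s_*=s_*(a,b,c)>0$, the vacuum manifold is
$$
\cN:=f^{-1}(0)=\left\{s_*\left(\n\otimes\n-\tfrac13\I\right):\n\in\Ss^2\right\}\simeq\R\mathbb P^2,
$$
and $f$ is comparable to $\dist^2(\cdot,\cN)$ near $\cN$. Let $\lambda_1\geq\lambda_2\geq\lambda_3$ be the eigenvalues of $\Q$. Where $\lambda_1>\lambda_2$, the leading eigenvector defines the smooth nearest point projection $\Pi$ onto $\cN$. The director is thus undefined exactly on the \emph{core set}
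$$
\cZ(\Q):=\{x:\lambda_1(\Q(x))=\lambda_2(\Q(x))\}.
$$
Since $\pi_2(\cN)=\mathbb Z$ and $\pi_1(\cN)=\mathbb Z_2$, the model has both point defects and line defects. We call $\Q_\va$ a \emph{local minimizer} if it minimizes \eqref{LdG} in each ball $B\subset\subset\om$ among maps with the same trace on $\pa B$. Local minimizers are smooth.

\subsection{Vanishing elasticity limit}
If the energy stays bounded as $\va\to0^+$, only point defects appear, and the limit is well understood. Minimizers converge to a minimizing harmonic map, smoothly away from a locally finite set \cite{MZ10,NZ13}. Fu, Wang, and Wang \cite{FWW25a} proved a uniform $L^{3,\infty}$ gradient bound and the sharp rate $\int_K\va^{-2}f(\Q_\va)\leq C\va$.

Line defects appear under the weaker assumption
\begin{equation}
E_\va(\Q_\va,\om)\leq M(|\log\va|+1),\quad\|\Q_\va\|_{L^\infty(\om)}\leq M.\label{H}
\end{equation}
Canevari \cite{Can17} showed that the energy then concentrates on a set $S$ made of straight segments. In $\om\setminus S$, the minimizers converge to a harmonic map $\Q_0$ with isolated singularities. The leading order of the energy is described by the $\Gamma$-convergence theorem of \cite{CO21}. Uniform $W^{1,p}$ estimates for $p<2$ and an upper bound for the bulk energy were obtained in \cite{FWW25b}. See \cite{CFW26a,CFW26b} for general vacuum manifolds, higher dimensions, and global minimizers.

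To our knowledge, these results leave three questions open. Can infinitely many point defects accumulate at a line? What do $\Q_0$ and $\Q_\va$ look like near a line? What is the energy beyond the order $|\log\va|$? In two dimensions, the structure of the defects and the renormalized energy are known \cite{BBH94,Can15,MRS21}. For the complex Ginzburg-Landau model in three dimensions \cite{LR99,CJ17}, the phase of the limit solves a linear equation, so the first question does not arise. Here the limit problem is nonlinear and has singularities of its own.

\subsection{Main results}
Given a line $\ell$, let $(\rho,\theta,z)$ be cylindrical coordinates with axis $\ell$, and set
$$
\p:=\left(\cos\tfrac\theta2,\sin\tfrac\theta2,0\right),\quad\PP_*:=s_*\left(\p\otimes\p-\tfrac13\I\right),\quad\kappa:=\tfrac\pi2s_*^2.
$$
A \emph{planar disclination} with axis $\ell$ is a map $R\PP_*R^{\mathrm T}$ with constant $R\in SO(3)$. Let $I(t)$ be the minimum of the two-dimensional energy $E_1$ on the disk $D_t$ with boundary value $\PP_*$. The function $I(t)-\kappa\log t$ is non-increasing, and it is bounded below \cite{Can17,MRS21}. Its limit $\gamma$ as $t\to+\infty$ is the \emph{core energy}.

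\begin{defn}\label{flat}
A map $\Q_\va$ is \emph{$\delta$-flat} in $B_r(x)$ if $E_\va(\Q_\va,B_r(x))\leq3\kappa r\log\f r\va$ and there is a planar disclination $\PP$, with axis through $x$, such that
$$
|\Q_\va-\PP|+\rho|\na(\Q_\va-\PP)|+\f\rho\va\dist(\Q_\va,\cN)\leq\delta\quad\text{in }B_r(x)\cap\{\rho\geq\delta r\}.
$$
\end{defn}

In both theorems, $\{\Q_\va\}$ are local minimizers satisfying \eqref{H}. The sequence $\Q_i:=\Q_{\va_i}$, the set $S$, and the limit $\Q_0$ are those of Canevari's theorem, recalled in Proposition \ref{can}. We write $\cZ_i:=\cZ(\Q_i)$.

\begin{thm}\label{main}
Each point of $S$ is the center of a ball in which $S$ is a diameter. There is a set $\Sigma\subset\om$, \emph{finite in every compact subset of $\om$}, with the following properties.
\begin{enumerate}
\item $\Q_0$ is smooth in $\om\setminus(S\cup\Sigma)$. Near each point of $S$, we have $|\na\Q_0|\leq C/\rho$, where $\rho=\dist(\cdot,S)$.
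\item Let $x_0\in S\setminus\Sigma$ and $\alpha\in(0,1)$. There is a planar disclination $\PP_{x_0}$ such that, near $x_0$,
$$
|\Q_0-\PP_{x_0}|+\rho|\na(\Q_0-\PP_{x_0})|\leq C|x-x_0|^\alpha.
$$
\item Let $x_0\in S\setminus\Sigma$ and let $\delta>0$ be small. There are $r_0,\Lambda>0$ such that, for large $i$, the map $\Q_i$ is $\delta$-flat in $B_r(y)$ for all $y\in\cZ_i\cap B_{r_0}(x_0)$ and all $r\in[\Lambda\va_i,r_0]$.
\item For each compact $K\subset\om\setminus\Sigma$, there is $C>0$ such that, for large $i$,
$$
e_{\va_i}(\Q_i)\leq C+\f C{(\va_i+\dist(\cdot,\cZ_i))^2}\quad\text{in }K.
$$
\end{enumerate}
\end{thm}

\begin{thm}\label{energy}
Let $U\subset\subset\om$ be a ball in which $S$ is a diameter, and take this diameter as the $z$-axis. Let $\cC=D_r\times J\subset\subset U$, where $J$ is an interval. Then the renormalized energy
$$
\mathcal W(\Q_0,\cC):=\lim_{t\to0^+}\int_{\cC\cap\{\rho>t\}}\left(\f12|\na\Q_0|^2-\f{s_*^2}{4\rho^2}\right)\ud x
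$$
is finite, and there are rigid motions $\Phi_i\to\mathrm{id}$ such that
\begin{gather}
E_{\va_i}(\Q_i,\Phi_i(\cC))=|J|\left(\kappa\log\f r{\va_i}+\gamma\right)+\mathcal W(\Q_0,\cC)+o(1),\label{expansion}\\
\pa_z(\Q_i\circ\Phi_i)\to\pa_z\Q_0\quad\text{strongly in }L^2(\cC).\label{tangential}
\end{gather}
Moreover, in the sense of Radon measures in $\om$,
\begin{equation}
\f1{\va_i^2}f(\Q_i)\ud x\rightharpoonup\f\kappa2\,\cH^1\llcorner S.\label{bulk}
\end{equation}
\end{thm}

\begin{rem}
Off the lines, the bulk energy is $O(\va)$ by \cite{FWW25a}. Formula \eqref{bulk} completes this estimate: along the lines, the bulk energy tends to exactly $\f\pi4s_*^2$ per unit length. The theorems require no boundary condition. They apply in the interior to all global minimizers satisfying \eqref{H}.
\end{rem}

\begin{rem}
The set $\Sigma\setminus S$ consists of the usual point defects. The set $\Sigma\cap S$ consists of the points of the lines at which the renormalized energy has positive density. We prove that this set is locally finite, but we do not decide whether it is empty. Theorem \ref{energy} holds across such points.
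\end{rem}

\begin{rem}
The first sentence of Theorem \ref{main} reflects the length minimality of $S$, for which see \cite{CO21}. We do not regard it as new, and we include a short proof for local minimizers.
\end{rem}

\subsection{Difficulties and strategies}
The map $\Q_0$ has infinite energy near $S$, and at first it is minimizing only against perturbations supported away from $S$. Our main observation is that this weak minimality is already enough. Each circle around a line carries at least the energy of a closed geodesic, so the renormalized energy is a nonnegative measure. We show that it is finite. Since a line has zero capacity, $\Q_0$ then also minimizes it against perturbations that reach the line. This gives a monotonicity formula centered on $S$, and we can run the scheme of Schoen and Uhlenbeck \cite{SU82}. The comparison maps come from an antiperiodic version of the averaged projection of Hardt, Kinderlehrer, and Lin \cite{HKL88,HL87}. Regularity along a prescribed singular set has been studied for hyperbolic targets \cite{LT92}, where negative curvature rules out point singularities.

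For Theorem \ref{energy}, the difficulty is that any surgery on the line at a fixed scale costs a multiple of $|\log\va|$. We therefore cut the line at the scale $|\log\va|^{-2}$, where this cost is negligible. Theorem \ref{main}(3), together with a maximal function argument in the spirit of Allard \cite{All72}, controls $\Q_\va$ at all intermediate scales. Formula \eqref{bulk} then follows by varying $\va$ in the lower bound.

\subsection{Organization of this paper}
Section \ref{pre} collects known results and some elementary constructions. Section \ref{disc} develops the regularity theory of the limit problem. The main theorems are proved in Section \ref{pf}, and their sharpness is discussed in Section \ref{sharp}.

\subsection{Notations and conventions}
\begin{itemize}
\item $C$ denotes positive constants that may change from line to line. We pass to subsequences without relabeling.
\item $L_i:=|\log\va_i|$. We write $x=(x',z)$, and $\na'$ is the gradient in $x'$.
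\item $\zeta$ is a fixed smooth non-decreasing function with $\zeta=0$ on $(-\infty,1]$, $0<\zeta<1$ on $(1,2)$, and $\zeta=1$ on $[2,+\infty)$.
\item If $\Q=s_*(\n\otimes\n-\f13\I)$ with $|\n|=1$, then $\f12|\na\Q|^2=s_*^2|\na\n|^2$.
\end{itemize}

\section{Preliminary}\label{pre}

\subsection{Compactness}
The next statement is \cite[Theorem 1 and Proposition 2]{Can17}, combined with the interior convergence results of \cite{MZ10,NZ13}.

\begin{prop}\label{can}
Let $\Q_i$ be local minimizers satisfying \eqref{H}, with $\va_i\to0^+$. Up to a subsequence, there are a relatively closed set $S\subset\om$ and $\Q_0\in H^1_{\loc}(\om\setminus S,\cN)$ such that the following hold.
\begin{enumerate}
\item $L_i^{-1}e_{\va_i}(\Q_i)\ud x\rightharpoonup\kappa\cH^1\llcorner S$. Near each of its points, $S$ is a union of finitely many segments, at least two, issuing from that point. The map $\Q_0$ is non-contractible on small circles around each segment.
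\item $\Q_i\to\Q_0$ in $H^1_{\loc}(\om\setminus S)$ and $\va_i^{-2}f(\Q_i)\to0$ in $L^1_{\loc}(\om\setminus S)$. The map $\Q_0$ is a minimizing harmonic map in each ball $B\subset\subset\om\setminus S$.
\item The singular set $S_{\mathrm{pts}}$ of $\Q_0$ is locally finite in $\om\setminus S$. Locally uniformly in $\om\setminus(S\cup S_{\mathrm{pts}})$, we have $\Q_i\to\Q_0$, $\na\Q_i\to\na\Q_0$, and $\va_i^{-2}f(\Q_i)\to0$.
\end{enumerate}
\end{prop}

We also use the interior bound $|\na\Q_\va|\leq C/\va$ from \cite[Lemma A.1]{BBH93}, and the following facts about minimizing harmonic maps from three-dimensional domains into $\Ss^2$ \cite{SU82,HL87,HKL88}.
\begin{itemize}
\item A minimizer in $B_{2r}$ satisfies $\int_{B_r}|\na\n|^2\leq Cr$, with a universal constant.
\item Singular points are isolated. Small scaled energy implies smoothness with uniform bounds.
\item Any sequence of minimizers subconverges in $H^1_{\loc}$ to a minimizer, and it does so smoothly near the regular points of the limit.
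\end{itemize}

\subsection{Stress-energy identity}
The tensor $T_{jk}:=e_\va(\Q_\va)\delta_{jk}-\pa_j\Q_\va:\pa_k\Q_\va$ is divergence free.

\begin{lem}\label{stress}
Suppose that $S\cap U$ is a diameter of a ball $U$, with unit direction $\nu$. For each unit vector $e$,
$$
L_i^{-1}|\pa_e\Q_i|^2\ud x\rightharpoonup\kappa|e\times\nu|^2\,\cH^1\llcorner S\quad\text{in }U.
$$
\end{lem}
\begin{proof}
Assume that $0\in S$, and let $e\perp\nu$ and $\varphi\in C_c^1(U)$. Testing the identity with $\varphi(x)(x\cdot e)e$ gives
$$
\int\varphi\,T(e,e)=-\int(x\cdot e)\,T(\na\varphi,e)=o(L_i),
$$
because $x\cdot e=0$ on $S\cap U$. This proves the claim for $e\perp\nu$. Summing over two orthogonal choices of $e$ gives $\int\varphi(|\pa_\nu\Q_i|^2+2\va_i^{-2}f(\Q_i))=o(L_i)$. The general case follows.
\end{proof}

\subsection{Gluing and estimates on disks}
Let $\V_1$ be $\cN$-valued, let $\V_0$ be uniformly close to $\V_1$, and let $0\leq\chi\leq1$. We join the two maps by
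$$
[\V_0,\V_1]_\chi:=\Pi((1-\chi)\V_0+\chi\V_1)+(1-\chi)(\V_0-\Pi\V_0).
$$
This map is no farther from $\cN$ than $\V_0$. It is $C^1$-close to $\V_1$ whenever $\V_0$ is. Given an axis $\ell$, we measure the distance of a map $\V$ from the planar disclinations $\PP$ with that axis by
$$
\omega(\V;t,z):=\min_{\PP}\ \sup_{t\leq\rho\leq3t}\left(|\V-\PP|+t|\na(\V-\PP)|+\f t\va\dist(\V,\cN)\right),
$$
where the supremum is taken at height $z$.

\begin{lem}\label{disk}
There is $\delta_1>0$ such that the following hold for small $\va$.
\begin{enumerate}
\item Let $t\geq\va^{1/2}$, $\lambda\in[\f12,2]$, and $\omega:=\omega(\V;t,z)\leq K$. If $\Pi\V(\cdot,z)$ is non-contractible on $\pa D_{3t}$, then, at height $z$,
$$
\int_{D_{3t}}\left(\f12|\na'\V|^2+\f{f(\V)}{(\lambda\va)^2}\right)\ud x'\geq\kappa\log\f{3t}{\lambda\va}+\gamma-C(K)\,\omega.
$$
\item Let $t=t(z)\geq\va^{1/2}$ be $1$-Lipschitz on an interval, and assume that $\omega(z):=\omega(\V;t(z),z)\leq\delta_1$ there. There is an $H^1$ map $\wt\V$ on $\{\rho\leq3t(z)\}$, equal to $\V$ for $\rho\geq2t(z)$, such that for a.e. $z$,
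$$
\int_{D_{3t(z)}}e_\va(\wt\V)\ud x'\leq\kappa\log\f{3t(z)}\va+\gamma+C\omega(z)+o(1).
$$
The term $o(1)$ depends only on $\va$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We extend $\V$ to $D_{6t}$ with a planar boundary value. If $\omega\leq\delta_1$, the gluing formula does this at the cost $\kappa\log2+C\omega$. Otherwise, we cut off $\V-\Pi\V$ linearly and use a homotopy from $\Pi\V|_{\pa D_{3t}}$ to $\PP_*$. By the Arzel\`a-Ascoli theorem, this can be done at the cost $C(K)$. The extension has energy at least $I(\f{6t}{\lambda\va})\geq\kappa\log\f{6t}{\lambda\va}+\gamma$.

(2) The planar loops form a compact submanifold of $L^2(\Ss^1,\Ss_0)$, covered by $SO(3)$. Project the loop $\V(2t(z),\cdot,z)$ onto it and lift. This gives a path $R(z)$ with $|R'|\leq C\omega/t$, and $\PP^R:=R\PP_*R^{\mathrm T}$ is $C\omega$-close to $\V$ in the above sense. For $t\leq\rho\leq3t$, set $\wt\V:=[\V,\PP^R]_{1-\zeta(\rho/t)}$. The energy of this annulus is at most $\kappa\log3+C\omega$.

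For $\rho\leq t$, set $\wt\V:=R\,\mathbf U(x'/\va)R^{\mathrm T}$. Here $\mathbf U$ is a minimizer for $I(\va^{-1/2})$, extended by $\PP_*$; it is bounded by the maximum principle. The horizontal energy is $\kappa\log\f t\va+\gamma+o(1)$, and the $z$-derivative contributes at most $Ct^2|R'|^2\leq C\omega^2$.
\end{proof}

\subsection{Absence of junctions}

\begin{lem}\label{junction}
Each point of $S$ is the center of a ball in which $S$ is a diameter.
\end{lem}
\begin{proof}
Let the point be $0$, and let $y_1,\dots,y_q\in\Ss^2$ be the directions of the segments. If the claim fails, a closest pair, say $y_1,y_2$, is not antipodal. By Fatou's lemma, after scaling and passing to a subsequence, we may assume that $S$ is a cone in $B_2$, that $\pa B_1\cap S_{\mathrm{pts}}=\emptyset$, and that
$$
E_{\va_i}(\Q_i,\pa B_1)\leq(q\kappa+o(1))L_i.
$$
Let $e$ be the midpoint of the arc $y_1y_2$. Choose a thin, smooth, spherically convex neighborhood $A$ of this arc whose closure contains no other $y_j$, and on which $e\cdot y\geq c_0>0$.

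The loop $\Q_0|_{\pa A}$ is a product of two nontrivial elements of $\mathbb Z_2$, so it is contractible. In a thin band around $\pa A$, we can therefore deform $\Q_i|_{\pa B_1}$ into a map that is constant on $\pa A$, at a cost bounded independently of $i$. Perform this deformation in $B_1\setminus B_{1/2}$, and extend $0$-homogeneously elsewhere. We obtain $\V_i$ with $\V_i=\Q_i$ on $\pa B_1$ and $E_{\va_i}(\V_i,B_1)\leq(q\kappa+o(1))L_i$.

Let $G$ be the part of $B_{1/2}$ in the cone over $A$. Lemma \ref{disk}(1), applied in a chart around $y_1$, gives $E_{\va_i}(\V_i,G)\geq c_1L_i$ with $c_1>0$. For small $t>0$, the bi-Lipschitz map $\Psi(x)=x+t(\f12-|x|)e$ sends $G$ into itself and fixes $\pa B_{1/2}$. Replace $\V_i$ by $\V_i\circ\Psi^{-1}$ in $\Psi(G)$, and by its constant lateral value in $G\setminus\Psi(G)$. Since $x\cdot\na\V_i=0$ in $G$, the energy changes by at most
$$
-t\int_Ge_{\va_i}(\V_i)\,\f{e\cdot x}{|x|}\ud x+Ct^2E_{\va_i}(\V_i,G)\leq-\f{c_0c_1}2tL_i.
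$$
This contradicts minimality, because $E_{\va_i}(\Q_i,B_1)=(q\kappa+o(1))L_i$.
\end{proof}

\section{Minimizing disclinations}\label{disc}

In this section, $\ell$ is the $z$-axis. The ball $U$ is centered on $\ell$, and all sets $G$ are invariant under rotations about $\ell$. Let $\cA(U)$ be the class of $\Ss^2$-valued maps $\n(\rho,\theta,z)$ that are $H^1_{\loc}$ away from $\ell$ and satisfy
$$
\n(\rho,\theta+2\pi,z)=-\n(\rho,\theta,z).
$$
Integrals are taken over one period in $\theta$. We call $\n\in\cA(U)$ a \emph{minimizing disclination} if it minimizes the Dirichlet energy among the maps of $\cA(U)$ that agree with $\n$ outside a compact subset of $U\setminus\ell$.

\begin{lem}\label{limitmin}
If $U\subset\subset\om$ and $S\cap U=\ell\cap U$, then the director of $\Q_0$ is a minimizing disclination in $U$.
\end{lem}
\begin{proof}
By Proposition \ref{can}, $\Q_0$ is continuous in $U\setminus\ell$ except at isolated points, and it is non-contractible around $\ell$. Hence it lifts to a map in $\cA(U)$. Let $\V$ be the tensor of a competitor. Choose $\chi\in C_c^\infty(U\setminus\ell)$ equal to $1$ near the support of $\V-\Q_0$, such that the closure of $\{0<\chi<1\}$ misses $S_{\mathrm{pts}}$. Compare $\Q_i$ with $[\Q_i,\V]_\chi$ and let $i\to+\infty$.
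\end{proof}

\subsection{The excess}
For an antiperiodic $\R^3$-valued map $\mathbf v$, define
$$
X(\mathbf v,G):=\int_G\left(|\na\mathbf v|^2-\f{|\mathbf v|^2}{4\rho^2}\right)\ud x,
$$
where we integrate in $\theta$ first. Only the frequencies $\f12,\f32,\dots$ occur. Hence $X(\mathbf v,\cdot)$ is a nonnegative measure, and it does not change if we subtract $R\p$ from $\mathbf v$. For the director $\n$ of $\Q_0$, we have $\mathcal W(\Q_0,\cC)=s_*^2X(\n,\cC)$.

If $\n\in\cA(U)$, then on almost every circle around $\ell$,
\begin{equation}
\int|\pa_\theta\n|^2\ud\theta-\f\pi2\geq\int\left(|\pa_\theta\n|-\f12\right)^2\ud\theta,\qquad
\int|\pa_\theta\n|^2\ud\theta-\f\pi2\geq\f1C\min_{R\in SO(3)}\int|\n-R\p|^2\ud\theta.\label{loop}
\end{equation}
The first inequality holds because a curve joining antipodal points has length at least $\pi$. For the second, write $\n=A\cos\f\theta2+B\sin\f\theta2+\n^\perp$, where $\n^\perp$ contains the higher frequencies. The left side controls $\|\n^\perp\|_{H^1}^2$, hence $\|\n^\perp\|_{L^\infty}^2$. Since $|\n|=1$, the pair $(A,B)$ is within $C\|\n^\perp\|_{L^\infty}$ of an orthonormal pair.

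Let $G$ be generated by a connected Lipschitz domain compactly contained in the half-plane $\{\rho>0\}$. Combining \eqref{loop} with the Poincar\'e inequality in the variables $(\rho,z)$, we find a constant $R\in SO(3)$ with
\begin{equation}
\int_G\left(|\na(\n-R\p)|^2+\rho^{-2}|\n-R\p|^2\right)\leq C(G)X(\n,G).\label{poincare}
\end{equation}
Here the gradient term is bounded using $X(\n-R\p,G)=X(\n,G)$. The constant is invariant under dilations and under translations along $\ell$.

\begin{lem}\label{cell}
There is $\eta_1>0$ with the following property. Let $\n$ be a minimizing disclination in $B_{5t}$ with $X(\n,B_{5t})\leq\eta t$, where $\eta\leq\eta_1$. Then $\n$ is smooth in $\{t\leq\rho\leq3t,\ |z|\leq t\}$, and for some $R\in SO(3)$ we have $|\n-R\p|+t|\na(\n-R\p)|\leq C\sqrt\eta$ on this set.
\end{lem}
\begin{proof}
By \eqref{poincare}, $\n$ is $H^1$-close to $R\p$ on a larger set. The small energy theorem gives smoothness with uniform bounds. The difference of the harmonic maps $\n$ and $R\p$ then solves a linear elliptic system with controlled coefficients, and interior estimates apply.
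\end{proof}

\subsection{Comparison maps}

\begin{lem}\label{interp}
Let $\n_0,\n_1\in\cA(U)$, and let $\chi(\rho,z)\in[0,1]$ be locally Lipschitz off $\ell$. Set $G:=\{0<\chi<1\}$. There is $\m\in\cA(U)$, equal to $\n_0$ on $\{\chi=0\}\cup\{\n_0=\n_1\}$ and to $\n_1$ on $\{\chi=1\}$, such that
$$
X(\m,G)\leq C\left(X(\n_0,G)+X(\n_1,G)+\int_G(|\na\chi|^2+\rho^{-2})|\n_0-\n_1|^2\right),
$$
provided that the right side is finite.
\end{lem}
\begin{proof}
Put $\mathbf w:=(1-\chi)\n_0+\chi\n_1$ and $d:=|\n_0-\n_1|$, so that $1-|\mathbf w|^2\leq d^2/4$. Where $|\mathbf w|\geq\f12$, let $\m:=\mathbf w/|\mathbf w|$. There $|\mathbf w|^{-2}\leq1+d^2$.

Where $|\mathbf w|<\f12$, we have $d\geq1$. Let $\xi(\theta):=\xi_1\cos\f\theta2+\xi_2\sin\f\theta2$, with $(\xi_1,\xi_2)$ in the ball of radius $\f14$ of $\R^6$. Define $\m/2$ as the point where the ray from $\xi(\theta)$ through $\mathbf w$ meets $\pa B_{1/2}$. Then $\m$ is antiperiodic, and
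$$
|\na\m|\leq C\,\f{|\na\mathbf w|+\rho^{-1}}{|\mathbf w-\xi(\theta)|}.
$$
If $(\xi_1,\xi_2)$ is uniformly distributed, the law of $\xi(\theta)$ has a bounded density that does not depend on $\theta$. The mean of $|\mathbf w-\xi(\theta)|^{-2}$ is therefore bounded. As in \cite{HL87,HKL88}, a suitable choice of $(\xi_1,\xi_2)$ gives $\m\in\cA(U)$.

Combining the two regions, we obtain
$$
X(\m,G)\leq\int_G\f{|\pa_\theta\mathbf w|^2-\f14}{\rho^2}+C\int_G\left(|\pa_\rho\mathbf w|^2+|\pa_z\mathbf w|^2+\f{d^2}{\rho^2}(1+|\pa_\theta\mathbf w|^2)\right).
$$
Since $\chi$ does not depend on $\theta$, convexity bounds the first integral by $X(\n_0,G)+X(\n_1,G)$. For the last term, we use $d\leq2$, the inequality $|\pa_\theta\n_j|^2\leq\f12+2(|\pa_\theta\n_j|-\f12)^2$, and \eqref{loop}.
\end{proof}

\begin{lem}\label{finite}
If $\n$ is a minimizing disclination in $B_{4r}$, then $X(\n,B_r)\leq Cr$, with a universal constant.
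\end{lem}
\begin{proof}
For small $t>0$, apply Lemma \ref{interp} to $\n_0=\n$, $\n_1=\p$, and $\chi=\zeta(\rho/t)\,\zeta((3r-|z|)/\rho)$. We have $|\na\chi|\leq C/\rho$. The set $G$ lies in the union of the layers $\{t\leq\rho\leq2t\}$ and $\{\rho\leq3r-|z|\leq2\rho\}$. It is thus covered by balls $B_{\rho(x)/8}(x)$, $x\in G$, whose radii add up to at most $Cr$.

The universal energy bound in these balls gives $\int_G(|\na\n|^2+\rho^{-2})\leq Cr$. The map $\m$ is an admissible competitor, and it has no excess on $\{\chi=1\}$. Hence $X(\n,B_r\cap\{\rho\geq2t\})\leq X(\m,G)\leq Cr$. Let $t\to0^+$.
\end{proof}

The next lemma is the key step. It allows competitors that differ from $\n$ up to the axis.

\begin{lem}\label{free}
Let $\n$ be a minimizing disclination in $U$. Suppose that $\m\in\cA(U)$ agrees with $\n$ outside a concentric ball $U'\subset\subset U$. Then $X(\n,U')\leq X(\m,U')$.
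\end{lem}
\begin{proof}
We may assume that $X(\m,U')<+\infty$. Fix a small $\tau>0$, and let $t>0$ be much smaller. Cover $\ell\cap\overline{U'}$ by consecutive intervals $I_j$ of length $t/\tau^2$. Put
$$
G_j:=\{t<\rho<2t,\ z\in I_j\},\quad N_t:=\Big\{\rho<t/\tau,\ z\in\bigcup_jI_j\Big\}.
$$
By \eqref{poincare}, there are skew matrices $A_j$ with $|A_j|\leq C$ and
\begin{equation}
\int_{G_j}\rho^{-2}|\n-e^{A_j}\m|^2\leq C(\tau)(X(\n,G_j)+X(\m,G_j)).\label{frames}
\end{equation}
Let $I_j'$ be $I_j$ with a piece of length $t/\tau$ removed at each end. Multiply a logarithmic cutoff in $\rho$ by a linear cutoff in $z$. This gives $\psi_j(\rho,z)\in[0,1]$, supported in $\{\rho\leq t/\tau,\ z\in\overline{I_j}\}$ and equal to $1$ on $\{\rho\leq2t,\ z\in I_j'\}$, with
$$
\int|\na\psi_j|^2\leq\f{C|I_j|}{|\log\tau|}.
$$
Set $\m':=\exp(\sum_j\psi_jA_j)\,\m$. The rotation does not depend on $\theta$, so
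$$
X(\m',N_t)\leq2X(\m,N_t)+\f C{|\log\tau|}.
$$
Now apply Lemma \ref{interp} to $\n_0=\n$, $\n_1=\m'$, and $\chi=\zeta(\rho/t)$, and call the result $\m''$. We estimate $|\n-\m'|$ by \eqref{frames} over $I_j'$, and by $2$ over $I_j\setminus I_j'$. The latter part contributes at most $C\tau$. Hence
$$
X(\m'',N_t)\leq C(\tau)(X(\n,N_t)+X(\m,N_t))+\f C{|\log\tau|}.
$$
We have $\m''=\m$ outside $N_t$, and $\m''=\n$ for $\rho\leq t$. Thus $\m''$ is an admissible competitor, and $X(\n,U')\leq X(\m,U')+X(\m'',N_t)$. By Lemma \ref{finite}, both $\n$ and $\m$ have locally finite excess. Let $t\to0^+$ and then $\tau\to0^+$.
\end{proof}

\subsection{Monotonicity formula and compactness}

\begin{prop}\label{mono}
If $\n$ is a minimizing disclination in $U$ and $B_{r_1}\subset B_{r_2}\subset\subset U$, then
$$
\f{X(\n,B_{r_2})}{r_2}-\f{X(\n,B_{r_1})}{r_1}=2\int_{B_{r_2}\setminus B_{r_1}}\f{|\pa_r\n|^2}{|x|}\ud x.
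$$
\end{prop}
\begin{proof}
Write $X(\n,B_r)=\int_0^r(g_1+g_2)\ud s$, where $g_1(s)=\int_{\pa B_s}|\pa_r\n|^2$ and $g_2\geq0$ is the rest. Both terms are integrable. By Lemma \ref{free}, radial reparametrizations $s\mapsto s+t\xi(s)$ are admissible. The first variation is
$$
\int\left(g_1\left(\f{2\xi}s-\xi'\right)+g_2\xi'\right)\ud s=0.
$$
Letting $\xi$ approximate $s\mathbf 1_{\{s<r\}}$, we get $X(\n,B_r)=r(g_2(r)-g_1(r))$ for a.e. $r$. Therefore $(X(\n,B_r)/r)'=2g_1(r)/r$.
\end{proof}

\begin{prop}\label{compact}
Any sequence $\n_j$ of minimizing disclinations in $U$ subconverges in $H^1_{\loc}(U\setminus\ell)$ to a map $\n\in\cA(U)$ that is minimizing in balls away from $\ell$. Moreover, $X(\n_j,G)\to X(\n,G)<+\infty$ for all $G\subset\subset U$.
\end{prop}
\begin{proof}
Convergence away from $\ell$ is standard, and $\n$ has locally finite excess by Lemma \ref{finite}. It remains to exclude concentration on $\ell$.

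Let $\{0\}\times[-r,r]\subset U$ and $h(z):=\min\{t,(r-|z|)_+\}$. Apply Lemma \ref{interp} to $\n_j$, $\n$, and $\chi=\zeta(2h/\rho)$, so that $G=\{h<\rho<2h\}$. Since $\int_G\rho^{-2}<+\infty$, dominated convergence gives $\int_G\rho^{-2}|\n_j-\n|^2\to0$. The closure of $G$ meets $\ell$ only at two points, so Lemma \ref{finite} gives $X(\n_j,G)\to X(\n,G)$. By Lemma \ref{free},
$$
\limsup_{j\to+\infty}X(\n_j,\{\rho<2h\})\leq CX(\n,\{\rho<2h\}).
$$
The right side tends to $0$ with $t$.
\end{proof}

\subsection{Regularity and partial regularity}

\begin{prop}\label{reg}
For $\alpha\in(0,1)$, there are $\eta_0,C>0$ with the following property. Let $\n$ be a minimizing disclination in $B_4$ with $\eta:=X(\n,B_4)\leq\eta_0$. Then $\n$ is smooth in $B_1\setminus\ell$. For each $x_0\in\ell\cap B_1$, there is $R\in SO(3)$ such that
$$
|\n-R\p|+\rho|\na(\n-R\p)|\leq C\sqrt\eta\,|x-x_0|^\alpha\quad\text{in }B_1\setminus\ell.
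$$
Also, $X(\n,B_r(x_0))\leq C\eta r^{1+2\alpha}$ for $r\leq1$.
\end{prop}
\begin{proof}
By Proposition \ref{mono},
\begin{equation}
X(\n,B_r(x_0))\leq\eta r\quad\text{for }x_0\in\ell\cap B_3,\ r\leq1.\label{morrey}
\end{equation}
Hence Lemma \ref{cell} applies at all scales. In $B_2\setminus\ell$, the map $\n$ is smooth, and on each circle it is $C\sqrt\eta$-close to a loop $R\p$.

\emph{Step 1. A hole-filling inequality.} Let $0<\mu<\f1{32}$ and $h(z):=(8\mu-|z|)_+$. Put $G:=\{h<\rho<2h\}\subset B_{16\mu}$. We claim that
\begin{equation}
X(\n,B_{4\mu})\leq CX(\n,G).\label{hole}
\end{equation}
Let $R(\rho,z)\p$ be the nearest point projection in $L^2(\mathrm d\theta)$ of the loop $\n(\rho,\cdot,z)$ onto $\{R\p:R\in SO(3)\}$. This projection is Lipschitz near the manifold. Together with \eqref{loop}, this gives
$$
\int_G\left(|\na R|^2+\rho^{-2}|\n-R\p|^2\right)\leq CX(\n,G).
$$
Set $\n_1:=R(\max\{\rho,2h-\rho\},z)\,\p$. The reflection $\rho\mapsto2h-\rho$ is bi-Lipschitz in the variables $(\rho,z)$, and it increases the weight $\rho$ on $\{\rho<h\}$. Thus $X(\n_1,\{\rho<2h\})\leq CX(\n,G)$. Join $\n$ to $\n_1$ by Lemma \ref{interp} with $\chi=\zeta(2h/\rho)$. Lemma \ref{free} then gives \eqref{hole}.

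\emph{Step 2. The linearized problem.} Let $\n_j$ be minimizing disclinations with $0<\eta_j:=X(\n_j,B_4)\to0$. Rotate the target and use \eqref{poincare} and the elliptic estimates in Lemma \ref{cell}. A subsequence of $(\n_j-\p)/\sqrt{\eta_j}$ converges smoothly in $B_2\setminus\ell$ to a Jacobi field
$$
\mathbf v=2\phi\,\pa_\theta\p+\psi\,e_3,\qquad\Delta\phi=0,\quad\Delta\psi+\f\psi{4\rho^2}=0.
$$
Here $\phi$ is periodic and $\psi$ is antiperiodic. Since $X(\n_j,\cdot)=X(\n_j-\p,\cdot)$, we have
$$
X(\mathbf v,B_2)=\int_{B_2}\left(|\na\phi|^2+|\na\psi|^2-\f{\psi^2}{4\rho^2}\right)\leq1.
$$
Write $\psi=\psi_1\cos\f\theta2+\psi_2\sin\f\theta2+\psi^\perp$, where $\psi^\perp$ has frequencies at least $\f32$. The functions $\phi,\psi_1,\psi_2$ are harmonic off $\ell$ and have bounded Dirichlet integrals. Since $\ell$ has zero capacity, they are harmonic in $B_2$, and their gradients are bounded in $B_1$.

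The function $w:=\|\psi^\perp\|_{L^2(\mathrm d\theta)}$ satisfies
$$
\Delta w\geq\f{2w}{\rho^2}\quad\text{off }\ell,\qquad\int_{B_2}\left(|\na w|^2+\f{w^2}{\rho^2}\right)\leq C.
$$
It is therefore subharmonic in $B_2$ and bounded in $B_{3/2}$. The function $\rho+(z-z_0)^2$ is a supersolution for $\rho\leq\f12$. Comparison in $\{\rho<\f14,\ |z-z_0|<\f14\}$ gives $w\leq C\rho$ in $B_1$. Interior estimates at scale $\rho$ then yield $|\na\psi^\perp|\leq C$ in $B_{1/2}$. We conclude that $X(\mathbf v,B_{16\mu})\leq C\mu^3$.

\emph{Step 3. Decay.} By \eqref{morrey}, the parts of $G$ within distance $t$ of its two tips carry excess at most $C\eta_jt$. Hence \eqref{hole} and Step 2 give
$$
\limsup_{j\to+\infty}\eta_j^{-1}X(\n_j,B_{4\mu})\leq C_*\mu^3,
$$
with a universal $C_*$. Fix $\mu$ with $C_*\mu^3<\mu^{1+2\alpha}$. Arguing by contradiction, we find $\eta_0$ such that $X(\n,B_4)\leq4\eta_0$ implies $X(\n,B_{4\mu})\leq\mu^{1+2\alpha}X(\n,B_4)$. Iterating at the points of $\ell\cap B_2$ gives the stated decay of $X$.

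By Lemma \ref{cell}, $\n$ is now $C\sqrt\eta\,t^\alpha$-close to a map $R\p$ on each annular set of size $t$. The rotations of two overlapping sets differ by the same amount. Summing over dyadic scales proves the pointwise estimate.
\end{proof}

For $x_0\in\ell$, set $\Theta(x_0):=\lim_{r\to0^+}X(\n,B_r(x_0))/r$. Let $\Sigma(\n)$ be the union of $\{x_0\in\ell\cap U:\Theta(x_0)>0\}$ and the singular set of $\n$ in $U\setminus\ell$.

\begin{prop}\label{discrete}
Let $\n$ be a minimizing disclination in $U$. Then $\Sigma(\n)$ is locally finite in $U$, and $|\na\n|\leq C/\rho$ near each $x_0\in\ell\cap U$. Moreover,
\begin{equation}
\lim_{\beta\to0^+}\ \limsup_{y\in\ell,\ y\to x_0}\ \f{X(\n,B_{\beta|y-x_0|}(y))}{\beta|y-x_0|}=0.\label{conical}
\end{equation}
\end{prop}
\begin{proof}
Let $x_0=0$. By Propositions \ref{mono} and \ref{compact}, any sequence $\n(r_j\,\cdot)$ with $r_j\to0^+$ subconverges to a $0$-homogeneous map $\n_\infty$, and the excess converges. The map $\n_\infty$ is smooth off $\ell$, because its singular points there are isolated. Its excess on the unit sphere is finite. By homogeneity, $X(\n_\infty,B_\beta(\pm e_3))$ is at most $2\beta$ times the excess of a spherical cap of radius $\arcsin\beta$. Thus
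\begin{equation}
X(\n_\infty,B_\beta(\pm e_3))=o(\beta)\quad\text{as }\beta\to0^+.\label{caps}
\end{equation}
If \eqref{conical} fails, there are $\beta_j\to0^+$ and $y_j\to0$ for which the ratio is at least some $\eta>0$. By Proposition \ref{mono}, the ratio remains at least $\eta$ when $\beta_j$ is replaced by any fixed $\beta$. Taking $r_j=|y_j|$, we contradict \eqref{caps}.

By \eqref{conical} and Proposition \ref{reg}, there is $\beta>0$ such that, near $0$, the cone $\{\rho<\beta|z|\}$ contains no point of $\Sigma(\n)$, and $|\na\n|\leq C/\rho$ in this cone. On $\{\rho\geq\beta|z|,\ |x|=1\}$, every blow-up sequence subconverges smoothly, since its limit is smooth there. The same conclusions therefore hold outside the cone, in a punctured neighborhood of $0$.
\end{proof}

\section{Proof of main theorems}\label{pf}

\subsection{Persistence of flatness}
Suppose that $\Q_\va$ is $\delta$-flat in a ball, with $\delta$ small. Then $\cZ(\Q_\va)$ stays inside the tube of Definition \ref{flat}. It also meets every disk orthogonal to the axis whose boundary circle surrounds the tube within the ball. Otherwise, $\Pi\Q_\va$ would contract a non-contractible loop.

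\begin{lem}\label{persist}
For each small $\delta>0$, there are $\mu\in(0,\f14)$ and $\Lambda>0$ with the following property. Let $\Q_\va$ be a local minimizer with $|\Q_\va|\leq M$ that is $\delta$-flat in $B_r(x)$, where $r\geq\Lambda\va$. Then $\Q_\va$ is $\delta$-flat in $B_s(y)$ for all $y\in\cZ(\Q_\va)\cap B_{r/2}(x)$ and all $s\in[\mu^2r,\mu r]$.
\end{lem}
\begin{proof}
Normalize $x=0$ and $r=1$, with a fixed axis and a fixed planar disclination. Consider any sequence of such minimizers with $\va_i\to0^+$, and let $(S,\Q_0)$ be its limit in $B_1$.

The set $S$ lies in the tube $\{\rho\leq\delta\}$ and has length at most $3$. By Lemma \ref{junction}, it is a disjoint union of chords. A chord of the tube that meets $B_{3/4}$ has length close to $2$, so there is at most one such chord. There is one, say $\ell'$, because $\Q_0$ is non-contractible around the tube. By Lemma \ref{limitmin}, the director of $\Q_0$ is a minimizing disclination with axis $\ell'$ in a ball of radius $\f7{10}$.

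As $\delta\to0^+$, all such limits tend to a planar disclination away from the axis. By Proposition \ref{compact}, their excess on the concentric ball of radius $\f23$ tends to $0$. For small $\delta$, Proposition \ref{reg} with $\alpha=\f12$ therefore applies along $\ell'$. It shows that $\Q_0$ is smooth off $\ell'$ in a neighborhood of $\overline B_{1/2}$. It also gives, for each $y\in\ell'\cap\overline B_{1/2}$, a planar disclination $\PP_y$ with axis $\ell'$ such that
$$
|\Q_0-\PP_y|+\dist(\cdot,\ell')|\na(\Q_0-\PP_y)|\leq C_0|\cdot-\,y|^{1/2}\quad\text{in }B_{1/40}(y).
$$
The constant $C_0$ does not depend on the sequence. Fix $\mu<\f1{80}$ with $C_0(2\mu)^{1/2}<\delta/2$.

If the lemma fails for this $\mu$, we find such a sequence, together with $y_i\in\cZ_i\cap B_{1/2}$ and $s_i\in[\mu^2,\mu]$, for which $\Q_i$ is not $\delta$-flat in $B_{s_i}(y_i)$. We may assume that $y_i\to y$ and $s_i\to s$. By Proposition \ref{can}(3), we have $y\in\ell'$, and the pointwise condition of Definition \ref{flat} holds for large $i$ with the translate of $\PP_y$ through $y_i$. The energy condition holds as well, since $E_{\va_i}(\Q_i,B_{s_i}(y_i))=(2\kappa s+o(1))L_i$. This is a contradiction.
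\end{proof}

\subsection{Proof of Theorem \ref{main}}
The first assertion is Lemma \ref{junction}. Let $\Sigma$ consist of $S_{\mathrm{pts}}$ and the points of $S$ where $\Theta>0$. Lemma \ref{limitmin} and Propositions \ref{reg} and \ref{discrete} show that $\Sigma$ is locally finite in $\om$, and they give (1) and (2).

Let $x_0\in S\setminus\Sigma$. By (2) and Proposition \ref{can}, there is a small $r_1>0$ such that $\Q_i$ is $\delta$-flat in $B_{r_1}(x_0)$ for large $i$. Apply Lemma \ref{persist} once at $x_0$, and then repeatedly at $y\in\cZ_i\cap B_{r_1/2}(x_0)$. This proves (3) with $r_0=\mu r_1$.

By Proposition \ref{can}(3), it suffices to prove (4) for $x$ near such a point $x_0$. Let $y\in\cZ_i$ be nearest to $x$, and put $d:=|x-y|$. Since $\cZ_i$ contains points tending to $x_0$, we have $y\in B_{r_0}(x_0)$ and $2d\leq r_0$. If $d\leq\Lambda\va_i$, we use $|\na\Q_i|\leq C/\va_i$.

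Otherwise, $\Q_i$ is $\delta$-flat in $B_{2d}(y)$. The point $x$ lies outside the tube of radius $2\delta d$. If it did not, the orthogonal disk of radius $3\delta d$ at the height of $x$ would contain a point of $\cZ_i$ within distance $5\delta d<d$ of $x$. Definition \ref{flat} now gives $e_{\va_i}(\Q_i)(x)\leq C(\delta d)^{-2}$. \qed

\subsection{Proof of Theorem \ref{energy}}
The renormalized energy is finite by Lemma \ref{finite}. Let $U$ be centered at $0$. Choose $h$ with $\overline J\subset(-h,h)$ and $(0,0,\pm h)\in U\setminus\Sigma$. Let $F\subset(-h,h)$ be the finite set of heights of the points of $\Sigma$ on the axis between these two points. Put $s_i:=L_i^{-2}$.

\emph{Step 1. Choice of the axis.} Fix a small $r_1>0$. By Lemma \ref{stress}, the function $z\mapsto\int_{D_{r_1}}|\pa_z\Q_i|^2\ud x'$ has $L^1$ norm $o(L_i)$ near $\pm h$. By the weak type estimate for the maximal function, there are heights $z_i^\pm\to\pm h$ at which its maximal function is $o(L_i)$. The disk $D_{r_1}\times\{z_i^\pm\}$ contains a point $y_i^\pm\in\cZ_i$, and $y_i^\pm\to(0,0,\pm h)$. Therefore
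\begin{equation}
\sup_{0<s<r_1/2}\ \f1s\int_{B_s(y_i^\pm)}|\pa_z\Q_i|^2=o(L_i).\label{maximal}
\end{equation}
Let $\delta>0$ be small. By Theorem \ref{main}(3), for some $r_0>0$ and all large $i$, the map $\Q_i$ is $\delta$-flat in $B_s(y_i^\pm)$ for all $s\in[s_i,r_0]$.

We claim that, for large $i$, all the corresponding axes make an angle at most $3\delta$ with the $z$-axis. Otherwise, rescale a sequence of offending balls to $B_1$. Since $\log(s/\va_i)\sim L_i$, estimate \eqref{maximal} and Lemma \ref{stress} show that the chord $\ell'$ in the proof of Lemma \ref{persist} is vertical. But this chord lies in the $\delta$-tube, so it makes an angle at most $2\delta$ with the axis of the tube. This proves the claim.

Put $h_i:=|y_i^+-y_i^-|/2$. Choose rigid motions $\Phi_i\to\mathrm{id}$ with $\Phi_i(0,0,\pm h_i)=y_i^\pm$, and set $\wt\Q_i:=\Q_i\circ\Phi_i$. These maps converge to $\Q_0$ as in Proposition \ref{can}. They do not depend on the parameters chosen below.

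\emph{Step 2. Choice of the tube.} By \eqref{conical} and Lemma \ref{cell}, we can fix $\beta\in(0,\f1{10})$ with the following property. If $z$ is close to $z_*\in F$ and $0<t\leq\beta|z-z_*|$, then $\omega(\Q_0;t,z)\leq\delta_1/2$. Next fix $\delta$ much smaller than $\beta\delta_1$. For small $\tau>0$ and $|z|<h_i$, define
$$
\hat t(z):=\min\{\tau,\beta(h_i-|z|)\},\quad t(z):=\min\{\hat t(z),\beta\dist(z,F)\},\quad G:=\{|z|<h_i,\ \rho<3\hat t(z)\}.
$$
The set $\{t<\tau\}$ has measure $O(\tau)$, and $\int\log(\hat t/t)\ud z=O(\tau)$. Below, $C$ does not depend on $\tau$, and $\sigma(\tau)$ denotes quantities that tend to $0$ with $\tau$. The terms $o(1)$ tend to $0$ as $i\to+\infty$ for fixed $\tau$.

By Theorem \ref{main}(1) and (2), the function $\omega_\tau(z):=\omega(\Q_0;\tau,z)$ is bounded uniformly in $\tau$. It tends to $0$ with $\tau$, locally uniformly for $z\notin F$. Hence $\int\omega_\tau\ud z\leq\sigma(\tau)$. By Step 1 and the convergence away from the axis,
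\begin{equation}
\omega(\wt\Q_i;\hat t(z),z)\leq
\begin{cases}
\omega_\tau(z)+o(1)&\text{if }\hat t(z)=\tau,\\
\delta_1&\text{if }s_i/2\leq h_i-|z|\leq\tau/\beta.
\end{cases}\label{omega}
\end{equation}
For the second line, we use flatness in the ball of radius $2(h_i-|z|)$ around the nearer tip. Rotating its axis to the vertical produces an error at most $C\delta/\beta$.

\emph{Step 3. Lower bound.} For $\lambda\in[\f12,2]$, let
$$
g_i^\lambda(z):=\int_{D_{3\hat t(z)}}\left(\f12|\na'\wt\Q_i|^2+\f{f(\wt\Q_i)}{(\lambda\va_i)^2}\right)\ud x'-\kappa\log\f{3\hat t(z)}{\lambda\va_i}-\gamma.
$$
Where $h_i-|z|\geq s_i$, we apply Lemma \ref{disk}(1) and \eqref{omega}. The remaining heights have measure $2s_i$, and there $g_i^\lambda\geq-CL_i$. Thus the negative part satisfies
\begin{equation}
\int_{-h_i}^{h_i}(g_i^\lambda)_-\ud z\leq\sigma(\tau)+o(1).\label{lower}
\end{equation}

\emph{Step 4. Upper bound.} We first replace $\wt\Q_i$ by $\Q_0$ near $F$. Let $\chi$ be a smooth cutoff, independent of $i$, equal to $1$ on $\{\rho\leq2\tau,\ \dist(z,F)\leq\tau/\beta\}$ and supported in $\{\rho<3\tau,\ \dist(z,F)<2\tau/\beta\}$. Outside $\{\rho<t(z)\}$, set $\W_i:=[\wt\Q_i,\Q_0]_\chi$. The transition region lies in $\{\rho\geq\tau\}$, where $\wt\Q_i\to\Q_0$ in $C^1$.

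Let $F_i:=F\cup\{\pm h_i\}$. At the heights with $\dist(z,F_i)\geq s_i/2$, we have $t(z)\geq\va_i^{1/2}$ and $\omega(\W_i;t(z),z)\leq\delta_1$. Where $t(z)=\tau$, we also have $\omega(\W_i;\tau,z)\leq\omega_\tau(z)+o(1)$. Use Lemma \ref{disk}(2) to fill the tube $\{\rho\leq3t(z)\}$ at these heights. Call the resulting map $\V_i$. It equals $\wt\Q_i$ outside $G$.

The region $\{3t<\rho<3\hat t\}$ is nonempty only near $F$. There $e_{\va_i}(\V_i)\leq C\rho^{-2}$, so this region contributes at most $C\int\log(\hat t/t)\ud z=O(\tau)$.

It remains to define $\V_i$ near each point $y=(0,0,z_*)$ with $z_*\in F_i$. The map is already defined in $B_{2s_i}(y)\setminus B_{s_i}(y)$, and its energy there is at most $Cs_iL_i$. Inside the filled tube, this follows from Lemma \ref{disk}(2). Outside it, we use flatness if $z_*=\pm h_i$, and $|\na\Q_0|\leq C/\rho$ if $z_*\in F$. Choose a sphere in this shell with energy at most $CL_i$, and replace $\V_i$ inside it by the $0$-homogeneous extension. This costs at most $Cs_iL_i=o(1)$.

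Now $\V_i$ agrees with $\wt\Q_i$ outside the union of $G$ and the two small balls at its tips. This union is compactly contained in $U$. By minimality,
$$
E_{\va_i}(\wt\Q_i,G)\leq\int_{-h_i}^{h_i}\left(\kappa\log\f{3\hat t(z)}{\va_i}+\gamma\right)\ud z+\sigma(\tau)+o(1).
$$
Together with \eqref{lower} for $\lambda=1$, this yields
\begin{equation}
\int_{-h_i}^{h_i}|g_i^1|\ud z+\int_G|\pa_z\wt\Q_i|^2\leq\sigma(\tau)+o(1).\label{twosided}
\end{equation}

\emph{Step 5. Conclusion.} For small $\tau$, we have $\hat t=\tau$ on $J$. By \eqref{twosided},
$$
\left|E_{\va_i}(\wt\Q_i,D_{3\tau}\times J)-|J|\left(\kappa\log\f{3\tau}{\va_i}+\gamma\right)\right|\leq\sigma(\tau)+o(1).
$$
By Proposition \ref{can}(2), the energy in $\cC\cap\{\rho>3\tau\}$ converges to
$$
\kappa|J|\log\f r{3\tau}+s_*^2X(\n,\cC\cap\{\rho>3\tau\}),
$$
where $\n$ is the director of $\Q_0$. Letting $i\to+\infty$ and then $\tau\to0^+$ proves \eqref{expansion}. In the same way, \eqref{twosided} and the strong convergence off the axis prove \eqref{tangential}.

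Finally, put $m_i:=\int_\cC\va_i^{-2}f(\wt\Q_i)$. The part of this integral over $\{\rho>3\tau\}$ is $o(1)$. By \eqref{lower} and \eqref{twosided},
$$
(\lambda^{-2}-1)m_i+\kappa|J|\log\lambda=\int_J(g_i^\lambda-g_i^1)\ud z+o(1)\geq-\sigma(\tau)-o(1),
$$
where we first take $\lambda=2$, for which the inequality shows that $m_i$ is bounded. Any limit point $m$ of $m_i$ then satisfies
$$
(\lambda^{-2}-1)m+\kappa|J|\log\lambda\geq0\quad\text{for all }\lambda\in[\tfrac12,2].
$$
Equality holds at $\lambda=1$, so the derivative vanishes there and $m=\kappa|J|/2$. This holds for every cylinder $\cC$. Since $\Phi_i\to\mathrm{id}$ and the bulk energy vanishes off $S$, we obtain \eqref{bulk}. \qed

\section{Sharpness of the main theorems}\label{sharp}

Sequences with $S\neq\emptyset$ exist. For instance, the two-dimensional minimizers with non-contractible boundary data studied in \cite{Can15} have an interior defect. Extended independently of $z$, they are local minimizers in three dimensions, as one sees by slicing.

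The bound in Theorem \ref{main}(4) is optimal along every line. Indeed, let $x$ be near a point of $S\setminus\Sigma$, with $d:=\dist(x,\cZ_i)\geq\Lambda\va_i$. The proof of (4) shows that the estimate of Definition \ref{flat} holds at $x$. Since $|\na\PP|^2=s_*^2/(2\rho^2)$, it gives $e_{\va_i}(\Q_i)(x)\geq C^{-1}d^{-2}$.

The rigid motions in Theorem \ref{energy} cannot be omitted.

\begin{prop}
There are local minimizers satisfying \eqref{H} and a cylinder $\cC=D_r\times J$ around a line of $S$ such that $E_{\va_i}(\Q_i,\cC)-\kappa|J|L_i\to+\infty$.
\end{prop}
\begin{proof}
Start from any sequence with $S\neq\emptyset$, and choose $\cC$ so that its closure misses $\Sigma$. Let $\wt\Q_i$ be given by Theorem \ref{energy} for a slightly larger cylinder. Compose $\wt\Q_i$ with the rotation by the angle $L_i^{-1/4}$ about a horizontal line through the center of $\cC$. The new maps are local minimizers near $\overline\cC$, with the same limit.

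By Lemma \ref{stress} and \eqref{tangential}, the integral of the square of their $z$-derivative over $\cC$ is at least $C^{-1}L_i^{1/2}$. By Lemma \ref{disk}(1), the rest of their energy is at least $\kappa|J|L_i-C$.
\end{proof}

\end{document}
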